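\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumptions}[theorem]{Assumptions}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bigO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\title{Asymptotics of Hankel determinants and $\beta$-ensemble partition functions for potentials with infinitely many cuts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain the large-$n$ expansion of the partition function of a $\beta$-ensemble, for every $\beta>0$ and every confining potential of class $C^r$ with $r>1$. Nothing is assumed about the equilibrium measure: its support may have infinitely many components, and its density may vanish to infinite order. The terms of order $n^2$, $n\log n$ and $n$ have the same form as for regular potentials, and the remainder is $\bigO(n^{1/r}\log^6n)$. We also prove that the exponent $1/r$ is optimal for every $\beta$ and every $r$. For $C^\infty$ potentials the remainder is smaller than every power of $n$, and no better general bound exists. The case $\beta=2$ gives the asymptotics of Hankel determinants. The proof combines polynomial approximation of the potential, a discrepancy estimate and a change of variables.
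\end{abstract}

\section{Introduction and main results}

\subsection{$\beta$-ensembles and equilibrium measures}

Fix $\beta>0$ and put $b=\beta/2$. Let $V:\R\to\R$ be continuous, with
\begin{equation}\label{growth}
V(x)/\log(1+x^2)\to+\infty\qquad\text{as }|x|\to\infty .
\end{equation}
The $\beta$-ensemble with potential $V$ is the probability measure $Z_n(V)^{-1}e^{-bH_V(\mathbf x)}d\mathbf x$ on $\R^n$, where
\begin{equation}
H_V(\mathbf x)=\sum_{i\ne j}\log\frac1{|x_i-x_j|}+n\sum_{i=1}^nV(x_i),
\qquad Z_n(V)=\int_{\R^n}e^{-bH_V(\mathbf x)}\,d\mathbf x .
\end{equation}
For $\beta=1,2,4$ it is the eigenvalue law of an orthogonal, unitary or symplectic ensemble. For $\beta=2$, Heine's formula gives
\begin{equation}\label{heine}
Z_n(V)=n!\,D_n(V),\qquad D_n(V)=\det\Big(\int_\R x^{j+k}e^{-nV(x)}dx\Big)_{j,k=0}^{n-1}.
\end{equation}

For a compactly supported measure $\mu$, write
\begin{equation}
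g_\mu(z)=\int\log|z-y|\,d\mu(y),\qquad I_V(\mu)=\int (V-g_\mu)\,d\mu .
\end{equation}
The energy $I_V$ has a unique minimizer $\mu_V$ among probability measures, called the equilibrium measure. It has compact support and is characterized by the existence of a constant $\ell$ such that
\begin{equation}\label{EL}
V-2g_{\mu_V}\ge\ell\quad\text{quasi-everywhere},\qquad V-2g_{\mu_V}\le\ell\quad\text{on }\supp\mu_V;
\end{equation}
see \cite[Chapter I]{ST}. The same is true for the minimization over measures on a compact interval.

If $V$ is real analytic, then $\supp\mu_V$ consists of finitely many intervals, called cuts \cite{DKM}. Generically such a potential is regular \cite{KM}: the density is positive inside the cuts, it has square-root zeros at their endpoints, and the first inequality in \eqref{EL} is strict off the support. This structure is lost for potentials that are only smooth. Every compactly supported $C^\infty$ probability density is the equilibrium density of a $C^\infty$ potential. In particular, there can be infinitely many cuts, and the density can vanish on a Cantor set.

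\subsection{Asymptotics of the partition function}

If $d\mu=\rho\,dx$, let $S(\mu)=-\int\rho\log\rho\,dx$ be the entropy of $\mu$. When $S(\mu_V)$ is finite, we define the remainder $\cR_n(V)$ by
\begin{equation}\label{expansion}
\log Z_n(V)=-bn^2I_V(\mu_V)+bn\log n+n\big[(1-b)S(\mu_V)+c_\beta\big]+\cR_n(V),
\end{equation}
where
\begin{equation}
c_\beta=b\log(2\pi b)-b-\log\Gamma(1+b).
\end{equation}
The leading term of \eqref{expansion} is classical \cite{BAG,J}. For regular analytic potentials $\cR_n(V)=\bigO(\log n)$, and much finer expansions are available. We refer to \cite{EM,BI,BG1} for one cut and to \cite{Sh1,BG2,CFWW} for several cuts. For instance, if $\beta=2$ and there are $m$ cuts, then
\begin{equation}\label{mcut}
\log D_n(V)=-n^2I_V(\mu_V)+n\log(2\pi)-\frac m{12}\log n+\bigO(1),
\end{equation}
and Charlier, Fahs, Webb and Wong \cite{CFWW} computed the bounded term. Bleher and Its \cite{BI} also treated the singular quartic potential at which two cuts merge.

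Without analyticity, the closest result is due to Lebl\'e and Serfaty \cite{LS}. They proved an expansion with remainder $o(n)$ for all $\beta$, assuming that the support has finitely many components and that the density is H\"older continuous with controlled vanishing. Bekerman, Lebl\'e and Serfaty \cite{BLS} proved central limit theorems for smooth potentials with finitely many cuts and finitely many singular points of finite order.

All these results beyond the leading term restrict the shape of $\mu_V$, and \eqref{mcut} has no meaning when $m=\infty$. This leaves two questions. Is the term of order $n$ in \eqref{expansion} correct for every smooth potential? If so, how large can the remainder be? We know of no answer to either question in the literature. We answer the first affirmatively and determine the optimal exponent in the second.

\subsection{Statement of results}

Our hypotheses concern only the potential.

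\begin{assumptions}\label{ass}
\
\begin{itemize}
\item[(i)] The function $V$ is continuous and satisfies \eqref{growth}.
\item[(ii)] The sequence $d_n\ge1$ is nondecreasing, and $d_{2n}\le\theta d_n$ for some $\theta<2$ and all large $n$.
\item[(iii)] For every compact interval $J$ there are a constant $C$ and real polynomials $W_n$ such that
\begin{equation}\label{approx}
\deg W_n\le Cd_n,\qquad \sup_J|V-W_n|\le C/n .
\end{equation}
\end{itemize}
\end{assumptions}

\begin{theorem}\label{main}
Let $\beta>0$ and suppose that Assumptions \ref{ass} hold. Then $\mu_V$ has a density, its entropy is finite, and the remainder in \eqref{expansion} satisfies
\begin{equation}
\cR_n(V)=\bigO(d_n\log^6n),\qquad n\to\infty .
\end{equation}
\end{theorem}

For $r=m+\alpha$ with $m\in\mathbb N$ and $0<\alpha\le1$, we write $V\in C^r$ if $V^{(m)}$ is locally H\"older continuous with exponent $\alpha$. By Jackson's theorem \cite[Chapter 7]{DL}, such a function can be approximated on a compact interval within $\bigO(d^{-r})$ by polynomials of degree $d$. We may therefore take $d_n=n^{1/r}$. Together with \eqref{heine} and Stirling's formula, this gives the following.

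\begin{corollary}\label{cor}
Let $r>1$, and let $V\in C^r$ satisfy \eqref{growth}. Then $\cR_n(V)=\bigO(n^{1/r}\log^6n)$ for every $\beta>0$. In particular,
\begin{equation}
\log D_n(V)=-n^2I_V(\mu_V)+n\log(2\pi)+\bigO(n^{1/r}\log^6n).
\end{equation}
If $V\in C^\infty$, these remainders are $\bigO(n^\varepsilon)$ for every $\varepsilon>0$.
\end{corollary}

Our second theorem shows that the exponent cannot be lowered.

\begin{theorem}\label{sharp}
Let $\beta>0$, and let $\varepsilon_n>0$ be any sequence tending to zero.
\begin{itemize}
\item[(i)] For every $r>1$ there is $V\in C^r$ with $\displaystyle\limsup_{n\to\infty}\frac{|\cR_n(V)|}{\varepsilon_nn^{1/r}}=\infty$.
\item[(ii)] There is $V\in C^\infty$ with $\displaystyle\limsup_{n\to\infty}\frac{|\cR_n(V)|}{n^{\varepsilon_n}}=\infty$.
\end{itemize}
In both cases $V$ satisfies \eqref{growth} and $\mu_V$ has infinitely many cuts.
\end{theorem}

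\begin{remark}
By part (ii), the remainder for a $C^\infty$ potential need not be bounded by any power of $\log n$. Such a bound does hold in Gevrey classes. Suppose that $|V^{(k)}|\le C^{k+1}k!^{s}$ on each compact interval, where $s\ge1$. Jackson's theorem with $\lceil\log n\rceil$ derivatives then allows $d_n=\log^s(n+2)$, and so $\cR_n(V)=\bigO(\log^{6+s}n)$.
\end{remark}

\begin{remark}
We do not determine the best power of $\log n$ in Theorem \ref{main}. In particular, we do not know whether the logarithmic factor can be removed from Corollary \ref{cor}.
\end{remark}

\begin{remark}
The proof uses several known ideas. Comparison of $\beta$-ensembles by a change of variables is due to Shcherbina \cite{Sh2} and to Bekerman, Figalli and Guionnet \cite{BFG}. The formula for the equilibrium density of a polynomial potential is from \cite{DKM}. Our discrepancy estimate follows the principle of Blatt \cite{Bl} and Totik \cite{To}: an upper bound for a polynomial and a lower bound for its derivative at the zeros control the distribution of the zeros. We obtain these bounds from random Lagrange polynomials, which Ameur \cite{Am} used for planar ensembles. For regular one-cut potentials, sharper rigidity estimates are known \cite{BMP}.

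The point that allows an arbitrary support is Lemma \ref{kernel}. It bounds the cost of the change of variables by the total variation of the logarithm of the density. For a polynomial potential, and after a small regularization, this variation is at most linear in the degree up to a factor $\log n$, however singular the potential is.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:eq} describes the equilibrium measures of the polynomials $W_n$. Section \ref{sec:loc} locates the particles and shows that these measures converge rapidly to $\mu_V$. The change of variables is carried out in Section \ref{sec:change}. Theorems \ref{main} and \ref{sharp} are proved in Sections \ref{sec:main} and \ref{sec:sharp}, and the Appendix contains the Gaussian computation.

Throughout, $n$ is large, and $C$ denotes constants independent of $n$ that may change from line to line. We write $\|\cdot\|$ for the supremum norm and $\Var$ for the total variation on the interval $J$ under consideration. We also put $F_\mu(x)=\mu((-\infty,x])$.

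\section{Equilibrium measures}\label{sec:eq}

\subsection{Reduction to a bounded interval}

\begin{lemma}\label{compact}
If $L$ is large enough, the probability that some particle lies outside $[-L,L]$ is at most $e^{-n}$. The same $L$ works for all continuous potentials $U$ with $\sup_\R|U-V|\le1$.
\end{lemma}

\begin{proof}
Given $x_2,\dots,x_n$, the density of $x_1$ is proportional to $\prod_{j\ge2}|x-x_j|^\beta e^{-bnU(x)}$. We have
\[
|x-y|\le(1+|x|)(1+|y|),\qquad \frac12\int_{-1}^1\log|t-y|\,dt\ge\log(1+|y|)-C .
\]
Bound the normalizing integral from below by Jensen's inequality on $[-1,1]$. The conditional density is then at most $\exp\big(bn[2\log(1+|x|)+C-V(x)]\big)$. By \eqref{growth}, this is at most $(1+|x|)^{-3n}$ for $|x|\ge L$ if $L$ is large. Integration and a union bound finish the proof.
\end{proof}

Put $k_V(x,y)=-\log|x-y|+\frac12V(x)+\frac12V(y)$. Since $|x-y|^2\le(1+x^2)(1+y^2)$, we may enlarge $L$ so that
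\begin{equation}\label{kV}
k_V(x,y)>I_V(\mu_V)+1\qquad\text{for }|x|\ge L-1,\ y\in\R .
\end{equation}
Fix $J=[-L,L]$, and let $Z_n^J(V)$ be the integral of $e^{-bH_V}$ over $J^n$. By Lemma \ref{compact},
\begin{equation}\label{ZJ}
\log Z_n(V)=\log Z_n^J(V)+\bigO(e^{-n}).
\end{equation}

\subsection{The approximating potentials}

Let $W_n$ be the polynomials in \eqref{approx}, and let $\mu_n$ minimize $I_{W_n}$ among probability measures on $J$. Assumption \ref{ass}(ii) gives $d_n=o(n)$ and, for each fixed $p\ge0$,
\begin{equation}\label{dyadic}
\sum_{j\ge0}\frac{d_{2^jn}\log^p(2^jn)}{2^jn}\le C\,\frac{d_n\log^pn}{n}.
\end{equation}
A real polynomial $P$ satisfies $\Var P\le2\|P\|\deg P$. Applying this to $W_{2^{j+1}n}-W_{2^jn}$ and summing over $j$, we find
\begin{equation}\label{varVW}
\Var(V-W_n)\le Cd_n/n .
\end{equation}
We shall often use Markov's inequality: on any interval $J$, a polynomial $P$ satisfies $\|P'\|\le2(\deg P)^2\|P\|/|J|$.

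\begin{lemma}\label{poly}
For large $n$, the measure $\mu_n$ has the density
\begin{equation}\label{rhon}
\rho_n=\frac1\pi\sqrt{\max(q_n,0)},
\end{equation}
where $q_n$ is a real polynomial with $\deg q_n\le Cd_n$ and $\|q_n\|\le n^4$. Moreover, there is a constant $\ell_n$ such that
\begin{equation}\label{zetan}
\zeta_n:=W_n-2g_{\mu_n}-\ell_n\ \text{ is nonnegative on $J$ and vanishes on $\supp\mu_n$.}
\end{equation}
\end{lemma}

\begin{proof}
The second condition in \eqref{EL} says that $\int k_V(x,y)\,d\mu_V(y)\le I_V(\mu_V)$ on $\supp\mu_V$. By \eqref{kV}, $\mu_V$ is supported in $[-L+1,L-1]$. If $\|V-W_n\|\le\frac12$, then for $x,y\in J$ with $|x|\ge L-1$,
\[
k_{W_n}(x,y)>I_V(\mu_V)+\tfrac12\ge I_{W_n}(\mu_V)\ge I_{W_n}(\mu_n).
\]
Hence $\mu_n$ is also supported in $[-L+1,L-1]$.

It follows that $I_{W_n}$ is stationary when $\mu_n$ is pushed forward by $x\mapsto x+t\phi(x)$, for any smooth real $\phi$. This means that
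\[
\iint\frac{\phi(x)-\phi(y)}{x-y}\,d\mu_n(x)\,d\mu_n(y)=\int W_n'\phi\,d\mu_n .
\]
By linearity we may take $\phi(x)=1/(z-x)$ with $z\notin\R$. With $G(z)=\int(z-y)^{-1}d\mu_n(y)$, we obtain
\[
\Big(G(z)-\frac{W_n'(z)}2\Big)^2=-q_n(z),\qquad
q_n(z)=\int\frac{W_n'(z)-W_n'(y)}{z-y}\,d\mu_n(y)-\frac{W_n'(z)^2}{4}.
\]
Thus $G$ is locally bounded, and Stieltjes inversion gives \eqref{rhon}. Markov's inequality gives $\|q_n\|\le Cd_n^4\le n^4$. Since $\rho_n$ is bounded, $g_{\mu_n}$ is continuous. The variational conditions therefore hold everywhere, which is \eqref{zetan}.
\end{proof}

\section{Location of the particles}\label{sec:loc}

\subsection{A discrepancy estimate}

The next proposition needs the variational conditions only up to a bounded error.

\begin{proposition}\label{disc}
Let $J$ be any compact interval and let $a\ge1$. Let $Q$ be continuous on $J$, and let $\mu$ be a probability measure on $J$ with density at most $n^a$. Suppose that
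\begin{itemize}
\item[(a)] $|Q(x)-Q(y)|\le a$ whenever $|x-y|\le n^{-a}$;
\item[(b)] for some constant $\ell$, the function $Q-2ng_\mu-\ell$ is at least $-a$ on $J$ and at most $a$ on $\supp\mu$.
\end{itemize}
Let $\mathbf x\in J^n$ have density proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-bQ(x_i)}$. There is $C=C(\beta,a,J)$ such that, for $n\ge C$, each $x_i$ has a density bounded by $n^{a+4}$, and
\begin{equation}\label{discbound}
\sup_x\big|\#\{i:x_i\le x\}-nF_\mu(x)\big|\le C\log^2n
\end{equation}
with probability at least $1-1/n$.
\end{proposition}

\begin{proof}
We may assume $\ell=0$. Put $g=g_\mu$, $w=e^{-Q/2}$, $P(z)=\prod_j(z-x_j)$ and $p_i(z)=P(z)/(z-x_i)$. Condition (b) reads
\begin{equation}\label{wg}
w\le e^{a/2}e^{-ng}\ \text{ on }J,\qquad e^{-ng}\le e^{a/2}w\ \text{ on }\supp\mu .
\end{equation}

\emph{Step 1: each particle nearly maximizes its conditional density.}
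Let $p$ be a polynomial of degree less than $n$. By (a) and Markov's inequality on an interval of length $n^{-a}$,
\begin{equation}\label{markov}
|p(x)-p(y)|\,w(y)\le n^{a+3}|x-y|\,\|pw\|,\qquad x,y\in J,\quad |x-y|\le n^{-a}.
\end{equation}
Let $y$ maximize $|p|w$. Then $|p|w\ge\frac12e^{-a/2}\|pw\|$ at all points of $J$ within distance $\frac12n^{-a-3}$ of $y$. Hence
\begin{equation}\label{nikolskii}
\|pw\|^\beta\le n^{a+4}\int_J|pw|^\beta dx .
\end{equation}

Given the other particles, $x_i$ has density $|p_iw|^\beta/\int_J|p_iw|^\beta$. By \eqref{nikolskii} this is at most $n^{a+4}$, which proves the first assertion. Also by \eqref{nikolskii}, the event $|p_i(x_i)|w(x_i)<\varepsilon\|p_iw\|$ has probability at most $|J|\varepsilon^\beta n^{a+4}$. Put $A=(a+7)/\beta$. With probability at least $1-1/n$,
\begin{equation}\label{fekete}
|p_i(x_i)|\,w(x_i)\ge n^{-A}\|p_iw\|\qquad\text{for all }i .
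\end{equation}
We show that \eqref{fekete} implies \eqref{discbound}. Since $p_i(x_j)=0$ for $j\ne i$, \eqref{markov} and \eqref{fekete} give
\begin{equation}\label{sep}
|x_i-x_j|\ge\delta:=n^{-A-a-3},\qquad i\ne j .
\end{equation}
Set $\eta=\min(\delta n^{-2},n^{-2a-4})$. The bound on the density of $\mu$ gives $|g(z)-g(z')|\le Cn^a|z-z'|^{1/2}$. Therefore
\begin{equation}\label{gcont}
n|g(z)-g(z')|\le1\qquad\text{if }|z-z'|\le\eta .
\end{equation}

\emph{Step 2: an upper bound for $u=\log|P|-ng$.}
Choose $y_1,\dots,y_{n-1}$ with $F_\mu(y_j)=j/n$, and put $T(z)=\prod_j(z-y_j)$. The counting function of these points differs from $nF_\mu$ by at most $1$. Integration by parts gives
\[
\Big|\sum_j\phi(y_j)-n\int\phi\,d\mu\Big|\le\|\phi\|+\Var\phi
\]
for smooth $\phi$. Take $\phi(y)=\log|x+\mathrm i\eta-y|$ with $x\in J$. By \eqref{gcont},
\[
\log|T(x)|\le\log|T(x+\mathrm i\eta)|\le ng(x)+C\log n .
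\]
Hence $\|Tw\|\le n^C$ by \eqref{wg}.

Comparing leading coefficients in the Lagrange interpolation formula gives $1=\sum_iT(x_i)/p_i(x_i)$. So $|p_i(x_i)|\le n|T(x_i)|$ for some $i$. For this $i$, \eqref{fekete} yields
\[
M:=\|Pw\|\le|J|\,\|p_iw\|\le |J|\,n^{A+1}\|Tw\|\le n^C .
\]
The function $u$ is upper semicontinuous, subharmonic off $\supp\mu$, and harmonic at infinity with $u(\infty)=0$. By \eqref{wg}, $u\le\log M+a/2$ on $\supp\mu$. The maximum principle extends this bound to the Riemann sphere. Consequently,
\begin{equation}\label{upper}
u\le C\log n\ \text{ on }\mathbb C,\qquad M\ge e^{-a/2}.
\end{equation}

\emph{Step 3: a lower bound for $u$.}
For every $i$, \eqref{wg}, \eqref{fekete} and \eqref{upper} give
\[
|p_i(x_i)|e^{-ng(x_i)}\ge e^{-a/2}n^{-A}M/|J|\ge n^{-C}.
\]
On the circle $|z-x_i|=\eta$, \eqref{sep} gives $|p_i(z)|\ge(1-\eta/\delta)^n|p_i(x_i)|\ge\frac12|p_i(x_i)|$. With \eqref{gcont}, this shows that $u\ge-C\log n$ on each of these circles. Outside them $u$ is superharmonic, including at infinity. The minimum principle and \eqref{upper} therefore give
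\begin{equation}\label{ubound}
|u(z)|\le C\log n,\qquad \operatorname{Im}z\ge\eta .
\end{equation}

\emph{Step 4: the counting function.}
Let $\xi=\sum_i\delta_{x_i}-n\mu$ and $x\in J$. Then
\[
\partial_xu(x+\mathrm iy)=\int\frac{x-t}{(x-t)^2+y^2}\,d\xi(t).
\]
This is at most $2n|J|/y^2$ in absolute value. Since $u$ is harmonic in the upper half-plane, \eqref{ubound} also bounds it by $C(\log n)/y$ for $y\ge2\eta$. Integrate over $y\ge2\eta$, using the second bound for $y\le n$ and the first for $y>n$. We obtain
\begin{equation}\label{arctan}
\Big|\int\arctan\frac{x-t}{2\eta}\,d\xi(t)\Big|\le C\log^2n .
\end{equation}
Finally,
\[
\Big|\mathbf 1_{\{t\le x\}}-\frac12-\frac1\pi\arctan\frac{x-t}{2\eta}\Big|\le\min\Big(1,\frac{\eta}{|x-t|}\Big).
\]
By \eqref{sep}, the sum of the right-hand side over the particles is at most $1+2n\eta/\delta\le2$. Its integral against $n\mu$ is at most $Cn^{a+1}\eta\log(1/\eta)\le1$. As $\xi$ has total mass zero, \eqref{arctan} implies \eqref{discbound}.
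\end{proof}

\subsection{Convergence of the equilibrium measures}

We return to the setting of Section \ref{sec:eq}. Proposition \ref{disc} applies to $Q=nV$, with a fixed $a$, both for $\mu=\mu_n$ and for $\mu=\mu_{2n}$. Indeed, both densities are at most $n^3$. Condition (a) follows from \eqref{approx} and $\|W_n'\|\le n^2$, and condition (b) follows from \eqref{approx} and \eqref{zetan}.

\begin{corollary}\label{conv}
The measure $\mu_V$ has a density and finite entropy, and
\begin{equation}
n^2|I_V(\mu_n)-I_V(\mu_V)|\le Cd_n\log^2n,\qquad n|S(\mu_n)-S(\mu_V)|\le Cd_n\log^3n .
\end{equation}
\end{corollary}

\begin{proof}
Some configuration satisfies \eqref{discbound} for both $\mu_n$ and $\mu_{2n}$. Hence
\begin{equation}\label{FF}
\|F_{\mu_n}-F_{\mu_{2n}}\|\le Cn^{-1}\log^2n .
\end{equation}
Divide $J$ into at most $Cd_n$ intervals on which $q_n-q_{2n}$ does not change sign. By \eqref{rhon}, $\rho_n-\rho_{2n}$ does not change sign on them either. So \eqref{FF} gives
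\begin{equation}\label{L1}
\|\rho_n-\rho_{2n}\|_{L^1}\le Cd_nn^{-1}\log^2n .
\end{equation}
Considering the ranges $[0,n^{-3}]$ and $[n^{-3},n^3]$ separately, one checks that
\begin{equation}\label{tlogt}
|s\log s-t\log t|\le C\big(|s-t|\log n+n^{-2}\big),\qquad 0\le s,t\le n^3 .
\end{equation}
By \eqref{dyadic}, \eqref{L1} and \eqref{tlogt}, the densities $\rho_{2^jn}$ converge in $L^1$ to some $\rho$ as $j\to\infty$, and
\[
\|\rho_n\log\rho_n-\rho\log\rho\|_{L^1}\le Cd_nn^{-1}\log^3n .
\]
Since $I_V(\mu_m)\le I_V(\mu_V)+C/m$, lower semicontinuity of $I_V$ and uniqueness of its minimizer give $\rho\,dx=d\mu_V$. This proves the assertions about the entropy.

Summing \eqref{FF} gives $\|F_{\mu_n}-F_{\mu_V}\|\le Cn^{-1}\log^2n$. Since $I_{W_n}(\mu_n)\le I_{W_n}(\mu_V)$,
\[
0\le I_V(\mu_n)-I_V(\mu_V)\le\int(V-W_n)\,d(\mu_n-\mu_V)\le\Var(V-W_n)\,\|F_{\mu_n}-F_{\mu_V}\| .
\]
The energy estimate now follows from \eqref{varVW}.
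\end{proof}

\section{Change of variables}\label{sec:change}

\subsection{Regularization of the density}

The function $F_{\mu_n}$ is constant on the gaps of the support. To obtain an invertible map, we put a very small mass there. Let $\varepsilon=n^{-10}$ and
\[
\Phi(t)=\frac1\pi\Big(\frac{t+\sqrt{t^2+\varepsilon^4}}2\Big)^{1/2}.
\]
This function is smooth and increasing, and $0\le\Phi(t)-\frac1\pi\sqrt{\max(t,0)}\le\varepsilon$. Let $\nu$ be the probability measure on $J$ with density
\[
\varrho=\Phi(q_n)\Big/\int_J\Phi(q_n)\,dx .
\]
The denominator lies in $[1,1+|J|\varepsilon]$. Lemma \ref{poly} and Markov's inequality give
\begin{equation}\label{reg1}
\|\varrho-\rho_n\|\le Cn^{-8},\qquad \nu(J\setminus\supp\mu_n)\le Cn^{-10},
\end{equation}
\begin{equation}\label{reg2}
n^{-C}\le\varrho\le n^3,\qquad\|\varrho'\|+\|\varrho''\|\le n^C .
\end{equation}
Like $q_n$, the function $\varrho$ has at most $Cd_n$ intervals of monotonicity. Hence
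\begin{equation}\label{varlog}
\Var(\log\varrho)\le Cd_n\log n .
\end{equation}
By \eqref{reg1} and \eqref{tlogt}, we also have
\begin{equation}\label{reg3}
\|F_\nu-F_{\mu_n}\|+\|g_\nu-g_{\mu_n}\|+|I_V(\nu)-I_V(\mu_n)|+|S(\nu)-S(\mu_n)|\le Cn^{-2}.
\end{equation}

\subsection{Distortion of the logarithmic kernel}

Write $F=F_\nu$. It is a diffeomorphism of $J$ onto $[0,1]$. Define
\[
\cL(x,y)=\log\frac{F(x)-F(y)}{x-y}=\log\int_0^1\varrho\big(y+t(x-y)\big)\,dt .
\]

\begin{lemma}\label{kernel}
We have $\displaystyle\iint_{J^2}|\partial_x\partial_y\cL|\,dx\,dy\le Cd_n\log^2n$.
\end{lemma}

\begin{proof}
By \eqref{reg2}, $|\partial_x\partial_y\cL|\le n^{C_1}$ for some constant $C_1$. With $h=n^{-C_1}$, the strip $|x-y|<h$ contributes $\bigO(1)$. For $x<y$,
\[
\partial_x\partial_y\cL=K_1-K_2,\qquad K_1=\frac{\varrho(x)\varrho(y)}{(F(x)-F(y))^2},\qquad K_2=\frac1{(x-y)^2}.
\]
By the mean value theorem, $K_1/K_2=\varrho(x)\varrho(y)/\varrho(z)^2$ for some $z\in(x,y)$. Thus $|\log(K_1/K_2)|\le v(x,y)$, where $v(x,y)$ is the variation of $\log\varrho$ on $[x,y]$. It follows that
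\[
|K_1-K_2|\le v(x,y)\,(K_1+K_2).
\]
By Fubini's theorem,
\[
\iint_{y-x\ge h}vK_2\,dx\,dy=\int_J|(\log\varrho)'(z)|\iint_{\substack{x<z<y\\ y-x\ge h}}\frac{dx\,dy}{(y-x)^2}\,dz\le\Var(\log\varrho)\log\frac{|J|}h .
\]
For the term $vK_1$, substitute $s=F(x)$ and $t=F(y)$. Then $K_1\,dx\,dy$ becomes $(s-t)^{-2}ds\,dt$, the variation is unchanged, and $t-s\ge h\min\varrho$. The same computation bounds this term by $\Var(\log\varrho)\log(1/(h\min\varrho))$. Both logarithms are $\bigO(\log n)$, so \eqref{varlog} finishes the proof.
\end{proof}

\subsection{Transformation of the energy}

Let $\upsilon$ be Lebesgue measure on $[0,1]$. For $\mathbf s\in[0,1]^n$, set
\begin{equation}\label{ref}
\cH(\mathbf s)=\sum_{i\ne j}\log\frac1{|s_i-s_j|}+2n\sum_ig_\upsilon(s_i)-n^2\!\int g_\upsilon\,d\upsilon,
\qquad Y_n=\int_{[0,1]^n}e^{-b\cH(\mathbf s)}d\mathbf s .
\end{equation}
These quantities do not depend on $V$. Put
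\[
\Xi_n(V)=-bn^2I_V(\mu_V)+(1-b)nS(\mu_V).
\]

\begin{proposition}\label{transform}
Fix $C_0>0$. Let $x_1,\dots,x_n\in J$ be distinct, put $s_i=F(x_i)$, and suppose that
\begin{equation}\label{good}
\sup_{0\le s\le1}\big|\#\{i:s_i\le s\}-ns\big|\le C_0\log^2n .
\end{equation}
Then, uniformly over such configurations,
\begin{equation}\label{identity}
-bH_V(\mathbf x)-\sum_i\log\varrho(x_i)=\Xi_n(V)-b\cH(\mathbf s)-bn\sum_i\zeta_n(x_i)+\bigO(d_n\log^6n).
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi=\sum_i\delta_{x_i}-n\nu$. Expanding the double integral below gives
\[
H_V(\mathbf x)=n^2I_V(\nu)+n\int(V-2g_\nu)\,d\xi+\iint_{x\ne y}\log\frac1{|x-y|}\,d\xi(x)\,d\xi(y).
\]
We have $-\log|x-y|=-\log|F(x)-F(y)|+\cL(x,y)$ and $\cL(x,x)=\log\varrho(x)$. Moreover, $F$ maps $\xi$ to $\sum_i\delta_{s_i}-n\upsilon$. The left-hand side of \eqref{identity} therefore equals
\begin{equation}\label{five}
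-bn^2I_V(\nu)-b\cH(\mathbf s)-b\iint\cL\,d\xi\,d\xi+(b-1)\sum_i\log\varrho(x_i)-bn\int(V-2g_\nu)\,d\xi .
\end{equation}

Since $\xi$ has total mass zero, $\int\phi\,d\xi=-\int F_\xi\,d\phi$ for every continuous $\phi$ of bounded variation. By \eqref{good}, $\|F_\xi\|\le C_0\log^2n$. Lemma \ref{kernel} and \eqref{varlog} now give
\[
\iint\cL\,d\xi\,d\xi=\iint F_\xi(x)F_\xi(y)\,\partial_x\partial_y\cL\,dx\,dy=\bigO(d_n\log^6n),
\]
\[
\sum_i\log\varrho(x_i)=-nS(\nu)+\bigO(d_n\log^3n).
\]

For the last term of \eqref{five}, write
\[
V-2g_\nu=\ell_n+\zeta_n+(V-W_n)+2(g_{\mu_n}-g_\nu).
\]
The constant integrates to zero against $\xi$. By \eqref{varVW}, $n\int(V-W_n)\,d\xi=\bigO(d_n\log^2n)$. By \eqref{reg3}, $n\int(g_{\mu_n}-g_\nu)\,d\xi=\bigO(1)$. Since $\rho_n\le n^2$, we have $\|\zeta_n\|\le Cn^2$, so \eqref{zetan} and \eqref{reg1} give $n^2\int\zeta_n\,d\nu=\bigO(1)$. Hence
\[
n\int(V-2g_\nu)\,d\xi=n\sum_i\zeta_n(x_i)+\bigO(d_n\log^2n).
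\]
Finally, \eqref{reg3} and Corollary \ref{conv} allow us to replace $I_V(\nu)$ and $S(\nu)$ by $I_V(\mu_V)$ and $S(\mu_V)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:main}

The assertions about $\mu_V$ are contained in Corollary \ref{conv}. We next show that
\begin{equation}\label{compare}
\log Z_n(V)=\Xi_n(V)+\log Y_n+\bigO(d_n\log^6n).
\end{equation}
Under the substitution $s_i=F(x_i)$ we have $d\mathbf x=\prod_i\varrho(x_i)^{-1}d\mathbf s$. Thus the left-hand side of \eqref{identity} is the logarithm of the integrand of $Z_n^J(V)$ in the variables $\mathbf s$.

\emph{Upper bound.} Apply Proposition \ref{disc} with $Q=nV$ and $\mu=\mu_n$. In view of \eqref{reg3}, if $C_0$ is large, the configurations satisfying \eqref{good} carry at least half of $Z_n^J(V)$. Since $\zeta_n\ge0$, Proposition \ref{transform} gives
\[
Z_n^J(V)\le2Y_n\exp\big(\Xi_n(V)+Cd_n\log^6n\big).
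\]

\emph{Lower bound.} Proposition \ref{disc} applies to the law $Y_n^{-1}e^{-b\cH(\mathbf s)}d\mathbf s$, with the interval $[0,1]$, $Q=2ng_\upsilon$, $\mu=\upsilon$ and $a=3$. Under this law, \eqref{good} holds with probability at least $1-1/n$ if $C_0$ is large, and each $s_i$ has density at most $n^7$. By \eqref{reg1}, the probability that some $s_i$ lies in $F(J\setminus\supp\mu_n)$ is $\bigO(n^{-2})$. So with probability at least $\frac12$, \eqref{good} holds and $\zeta_n(x_i)=0$ for all $i$. Restricting the integral to these configurations gives
\[
Z_n^J(V)\ge\tfrac12Y_n\exp\big(\Xi_n(V)-Cd_n\log^6n\big).
\]
Together with \eqref{ZJ}, the two bounds prove \eqref{compare}.

It remains to find $Y_n$. The Gaussian potential $V_{\rm G}(x)=x^2/2$ satisfies Assumptions \ref{ass} with $d_n=1$. Comparing \eqref{compare} for $V_{\rm G}$ with \eqref{gauss} in the Appendix, we get
\[
\log Y_n=bn\log n+c_\beta n+\bigO(\log^6n).
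\]
Substitution into \eqref{compare} proves Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{sharp}}\label{sec:sharp}

We add cuts one at a time. On each new cut, the density may oscillate on a scale slightly smaller than the distance between particles. Such an oscillation changes the explicit terms of \eqref{expansion} by more than it changes $\log Z_n$.

Let $J_0=[1,2]$ and $J_k=[2^{-k},3\cdot2^{-k-1}]$ for $k\ge1$, and put $E=\{0\}\cup\bigcup_{k\ge0}J_k$. Fix a $C^\infty$ function $\zeta\ge0$ that vanishes exactly on $E$ and equals $x^2$ for large $|x|$. We identify densities with measures. For a bounded probability density $\rho$ supported in $E$, put
\[
V_\rho=2g_\rho+\zeta .
\]
This potential satisfies \eqref{growth}. By \eqref{EL}, its equilibrium measure is $\rho$, and
\begin{equation}\label{Irho}
I_{V_\rho}(\rho)=\int g_\rho\,\rho\,dx .
\end{equation}
We have $\sup_\R|V_\rho-V_{\tilde\rho}|\le C\sup|\rho-\tilde\rho|$. Hence, for fixed $n$, the remainder $\cR_n(V_\rho)$ is continuous in $\rho$ with respect to the supremum norm.

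We measure smoothness by $\|f\|_r=\int(1+|t|)^r|\widehat f(t)|\,dt$, which dominates the $C^r$ norm on $\R$ up to a constant. If $\sigma$ is smooth and compactly supported with $\int\sigma=0$, then $\widehat{g_\sigma}(t)=-\pi\widehat\sigma(t)/|t|$.

\subsection{Adding one cut}

\begin{lemma}\label{onecut}
Let $k\ge1$, $r>1$ and $\gamma>0$. Let $\rho_*$ be a smooth probability density supported in $J_0\cup\dots\cup J_{k-1}$. There is $c>0$ such that, for every sufficiently large $n$, some smooth probability density $\rho$ has the following properties:
\begin{itemize}
\item[(i)] $\rho>0$ in the interior of $J_k$, and $\rho=(1-\alpha)\rho_*$ off $J_k$, where $0<\alpha\le\gamma$;
\item[(ii)] $\sup|\rho-\rho_*|+\|V_\rho-V_{\rho_*}\|_r\le\gamma$;
\item[(iii)] $|\cR_n(V_\rho)|\ge cn^{1/r}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth probability density that is positive exactly in the interior of $J_k$. Let $\psi\not\equiv0$ be real, smooth and supported in that interior, with $|\psi|\le\chi/2$. We use two constants $B\ge1$ and $\kappa>0$, chosen below in this order. Put
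\[
\lambda=\kappa n^{1/r},\qquad\alpha=\lambda/n,\qquad\omega=B\lambda,\qquad
\sigma(x)=\frac\alpha\omega\,\frac{d}{dx}\big(\psi(x)\sin\omega x\big).
\]
Then $\int\sigma=0$, and $|\sigma|\le\frac34\alpha\chi$ for large $n$. Define
\[
\rho_\tau=(1-\alpha)\rho_*+\alpha\chi+\tau\sigma,\qquad V_\tau=V_{\rho_\tau},\qquad\tau\in\{-1,0,1\}.
\]
These three densities satisfy (i). The formula for $\widehat{g_\sigma}$ gives
\[
\widehat{g_\sigma}(t)=-\frac{\pi\alpha}{2\omega}\operatorname{sgn}(t)\big(\widehat\psi(t-\omega)-\widehat\psi(t+\omega)\big).
\]
Hence $\|g_\sigma\|_r\le C\alpha\omega^{r-1}=CB^{r-1}\kappa^r$, where $C$ depends only on $\psi$ and $r$. Once $B$ is fixed, we choose $\kappa$ so small that (ii) holds for all three densities when $n$ is large. Since $\widehat\psi$ decays faster than every power, the same formula gives, uniformly on $\R$,
\begin{equation}\label{f}
f:=2ng_\sigma=-\frac{2\pi}B\,\psi(x)\cos\omega x+\bigO(n^{-1}),\qquad nV_\tau=nV_0+\tau f .
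\end{equation}

For a quantity $X_\tau$ write $\Delta X=X_1+X_{-1}-2X_0$. We estimate this second difference for each term of \eqref{expansion}. The constants $c_1,c_2,C_1,C_2$ below are positive and independent of $B$ and $\kappa$.

By \eqref{Irho} and \eqref{f},
\begin{equation}\label{denergy}
\Delta\big(-bn^2I_{V_\tau}(\rho_\tau)\big)=-bn\int f\sigma\,dx=\Big(\frac{c_1}B+o(1)\Big)\lambda,\qquad c_1=\pi b\int\psi^2dx .
\end{equation}
For $|t|<y$ we have $(y+t)\log(y+t)+(y-t)\log(y-t)-2y\log y\ge t^2/y$. Hence, for large $n$,
\begin{equation}\label{dentropy}
-n\,\Delta S(\rho_\tau)\ge n\int_{J_k}\frac{\sigma^2}{\alpha\chi}\,dx\ge c_2\lambda .
\end{equation}

Let $\E_\tau$ denote expectation in the ensemble with potential $V_\tau$, and let $N$ be the number of particles in $J_k$. The potentials $V_\tau$ converge uniformly to $V_{\rho_*}$ and are uniformly Lipschitz on compact sets. The densities $\rho_\tau$ are uniformly bounded. So Lemma \ref{compact} and Proposition \ref{disc} apply and give
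\[
\E_\tau N=\lambda+\bigO(\log^2n).
\]
By Jensen's inequality and \eqref{f},
\[
\log\frac{Z_n(V_\tau)}{Z_n(V_0)}=-\log\E_\tau e^{b\tau\sum_if(x_i)}\le b\,\E_\tau\sum_i|f(x_i)|\le\frac{2\pi b\sup|\psi|}{B}\,\E_\tau N+\bigO(1).
\]
Also $\Delta\log Z_n(V_\tau)\ge0$ by the Cauchy--Schwarz inequality. Thus, for large $n$,
\begin{equation}\label{dZ}
0\le\Delta\log Z_n(V_\tau)\le C_1\lambda/B .
\end{equation}

Suppose first that $\beta\ne2$. Then \eqref{denergy}--\eqref{dZ} give
\[
|\Delta\cR_n(V_\tau)|\ge\Big(|1-b|c_2-\frac{c_1+C_1}B-o(1)\Big)\lambda .
\]

If $\beta=2$, the entropy term is absent and we need to improve \eqref{dZ}. Let $\varphi_0,\dots,\varphi_{n-1}$ be the orthonormal polynomials for the weight $e^{-nV_0}$. For a bounded positive function $h$, let $\mathsf M$ be the positive definite matrix with entries $\int h\varphi_j\varphi_l\,e^{-nV_0}dx$. By Heine's formula,
\[
\E_0\prod_ih(x_i)=\det\mathsf M\le e^{\operatorname{tr}\mathsf M-n}=\exp\Big(\E_0\sum_i\big(h(x_i)-1\big)\Big).
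\]
Taking $h=e^{\pm f}$ and using \eqref{f}, we find for large $n$ that
\[
\Delta\log Z_n(V_\tau)\le\E_0\sum_i\big(2\cosh f(x_i)-2\big)\le C_2\lambda/B^2 .
\]
With \eqref{denergy}, this gives
\[
|\Delta\cR_n(V_\tau)|\ge\Big(\frac{c_1}B-\frac{C_2}{B^2}-o(1)\Big)\lambda .
\]

In either case we can fix $B$ so large that $|\Delta\cR_n(V_\tau)|\ge c_3\lambda$ for some $c_3>0$ and all large $n$. One of the three densities then satisfies (iii) with $c=c_3\kappa/4$.
\end{proof}

\subsection{Adding infinitely many cuts}

For part (i) of the theorem, put $r_k=r$ and $t_n=\varepsilon_nn^{1/r}$. For part (ii), put $r_k=k+1$ and $t_n=n^{\varepsilon_n}$. In both cases $t_n=o(n^{1/r_k})$ for each fixed $k$.

Start with a smooth probability density $\rho^{(0)}$ that is positive exactly in the interior of $J_0$. Suppose that $\rho^{(k-1)}$ and $n_1<\dots<n_{k-1}$ have been chosen. Take $\gamma_k\le2^{-k}$ so small that changing $\rho^{(k-1)}$ by at most $\gamma_k$ in the supremum norm changes each of $\cR_{n_1},\dots,\cR_{n_{k-1}}$ by at most $2^{-k}$. Apply Lemma \ref{onecut} to $\rho^{(k-1)}$, with parameters $r_k$ and $\gamma_k$. For a sufficiently large $n_k$ we obtain a density $\rho^{(k)}$ such that
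\[
|\cR_{n_k}(V_{\rho^{(k)}})|\ge k\,t_{n_k}+1 .
\]

The densities $\rho^{(k)}$ converge uniformly to a probability density $\rho$. Its support is $E$, because $\prod_k(1-\gamma_k)>0$. By property (ii) of the lemma, $V_\rho\in C^r$ in the first case and $V_\rho\in C^\infty$ in the second. The steps after the $k$-th change $\cR_{n_k}$ by at most $1$ in total. Hence $|\cR_{n_k}(V_\rho)|\ge k\,t_{n_k}$ for every $k$, which proves Theorem \ref{sharp}. \qed

\appendix

\section{The Gaussian partition function}

For $V_{\rm G}(x)=x^2/2$, the equilibrium density is $\frac1{2\pi}\sqrt{4-x^2}$. Its energy is $\frac34$ and its entropy is $\log(2\pi)-\frac12$. Mehta's integral \cite[Chapter 17]{Me} gives
\[
Z_n(V_{\rm G})=(2\pi)^{n/2}(bn)^{-n/2-bn(n-1)/2}\prod_{j=1}^n\frac{\Gamma(1+bj)}{\Gamma(1+b)} .
\]
We use Stirling's formula together with $\sum_{j\le n}j\log j=\frac12n(n+1)\log n-\frac14n^2+\bigO(\log n)$. This yields
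\[
\log Z_n(V_{\rm G})=-\frac34bn^2+bn\log(bn)+n\Big[\log(2\pi)-\frac{1+b}2-\log\Gamma(1+b)\Big]+\bigO(\log n).
\]
By the definitions of $\Xi_n$ and $c_\beta$, this is the same as
\begin{equation}\label{gauss}
\log Z_n(V_{\rm G})=\Xi_n(V_{\rm G})+bn\log n+c_\beta n+\bigO(\log n).
\end{equation}

\end{document}
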